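\documentclass{amsart}

\usepackage{amsmath,amssymb,hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{problem}[subsection]{Problem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{remark}[subsection]{Remark}

\def\BC{{\mathbb{C}}}
\def\BK{{\mathbb{K}}}
\def\BQ{{\mathbb{Q}}}
\def\BR{{\mathbb{R}}}
\def\BT{{\mathbb{T}}}
\def\BZ{{\mathbb{Z}}}
\def\CC{{\mathcal{C}}}
\def\CE{{\mathcal{E}}}
\def\CF{{\mathcal{F}}}
\def\CI{{\mathcal{I}}}
\def\CJ{{\mathcal{J}}}
\def\CO{{\mathcal{O}}}
\def\CS{{\mathcal{S}}}
\def\CX{{\mathcal{X}}}
\def\fb{{\mathfrak{b}}}
\def\fg{{\mathfrak{g}}}
\def\fh{{\mathfrak{h}}}
\def\fl{{\mathfrak{l}}}
\def\fm{{\mathfrak{m}}}
\def\fn{{\mathfrak{n}}}
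\def\fp{{\mathfrak{p}}}
\def\ft{{\mathfrak{t}}}
\def\fu{{\mathfrak{u}}}
\def\fsl{{\mathfrak{sl}}}

\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Comm}{Comm}

\begin{document}

\title{A Paley--Wiener theorem for unramified Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the everywhere unramified Eisenstein series attached to the Borel subgroup of a split reductive group over a global field. We characterize their constant terms by explicit divisibility conditions, indexed by the nilpotent elements of the dual Lie algebra. The characterization is exact over function fields, and holds up to closure over number fields. For exceptional groups it requires a condition on the zeros of $L$-functions, which is satisfied over $\BQ$ and by the zeta function of every ordinary curve.
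\end{abstract}

\maketitle

\section{Introduction}

\subsection{}

Let $\mathbf{G}$ be a split connected reductive group over a global field $F$. Let $G$ be its complex dual group, with maximal torus $T$ and Weyl group $W$. The most basic automorphic functions on $\mathbf{G}$ are the pseudo-Eisenstein series which are induced from the Borel subgroup and are unramified at all places. Such a series is built from a function $f$ on a space $\CX$ of unramified characters, and it is determined by its constant term. Suitably normalized, the constant term is
\begin{equation}
\label{eqn:eis}
\Eis(f) = \sum_{w \in W} w \left[ f \prod_{\alpha > 0} \zeta(\alpha) \right]
\end{equation}
where $\alpha$ goes over the positive roots of $G$, and $\zeta$ is a completed Hecke $L$-function up to an elementary factor (see Section \ref{sec:eis}). We write $\CO(\CX)$ for the ring of regular functions on $\CX$ if $F$ is a function field, and for the ring of holomorphic functions if $F$ is a number field. The functions \eqref{eqn:eis} form an ideal
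$$
\CE = \Big\{ \Eis(f) \ \Big| \ f \in \CO(\CX) \Big\} \subset \CO(\CX)^W
$$

\begin{problem}
\label{prob}
Determine which $W$-invariant functions on $\CX$ belong to $\CE$.
\end{problem}

\noindent This is a Paley--Wiener problem, in the spirit of \cite{A, C}. It asks for all the relations between the values and the derivatives of the constant terms.

\subsection{}

For $G = GL_n$, formula \eqref{eqn:eis} is an iterated shuffle product (\cite{KSV, SV}). In this case, and over function fields, the answer is given by the wheel conditions, which are vanishing conditions in codimension two: see \cite{FHHSY, N1} for genus one and \cite{N2, NSS} for higher genus. Over $\BQ$, it was discovered in \cite{KSV} that the zeros of the Riemann zeta function produce relations for $GL_3$.

Much less is known for other groups. For a generic curve, \cite{SV} identifies $\CE$ with the part of the $K$-theory of a commuting variety which is induced from $T$, and necessary wheel conditions in $K$-theory were given in \cite{G}. The $L^2$-closure of the spherical Eisenstein series is understood (\cite{DHO, KO}), but its description does not see the zeros of $\zeta$. As far as we know, Problem \ref{prob} has remained open outside type $A$, apart from curves of genus zero. Our answer is the following.

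\begin{theorem}
\label{thm:main}
Assume that either all simple factors of $G$ are of classical type, or there are no resonant zeros in the sense of Definition \ref{def:resonant}. Then
$$
\CE = \CS
$$
where $\CS \subset \CO(\CX)^W$ is the ideal cut out by the divisibility conditions of Definition \ref{def:s}. The inclusion $\CE \subseteq \CS$ holds with no assumption.
\end{theorem}

\noindent There is one condition for every nilpotent $e \in \fg = \text{Lie } G$. It says that the restriction to the locus of characters which scale $e$ by the idele norm is divisible by a product of $\frac 12 \dim (G \cdot e)$ $L$-functions. The theorem covers
\begin{itemize}
\item all classical groups over all global fields;
\item all groups over $\BQ$;
\item all groups over the function field of an ordinary curve, for the principal component of $\CX$.
\end{itemize}
We do not settle the case of exceptional groups in the presence of resonant zeros. Over number fields, the functions $f$ which come from compactly supported data are only dense in $\CO(\CX)$, so the theorem describes the closure of their constant terms.

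We give two complements in Section \ref{sec:comp}. First, the wheel conditions are not sufficient in general: they already fail to cut out $\CE$ in type $D_4$. Second, for every reductive group, the localized $K$-theory of the genus $g$ commuting variety is induced from $T$, once it is pushed forward to the ambient vector space. For $GL_n$, the latter statement is due to \cite{N2}.

\subsection{}

The idea of the proof comes from Negu\c{t}'s description \cite{N3} of an integral form of quantum toroidal $\mathfrak{gl}_1$, which refines an argument of \cite{FHHSY} and was extended to quivers in \cite{JN}. There one specializes the variables along geometric progressions indexed by a partition, and asks for divisibility by an explicit product. Then one removes the specializations one at a time, by subtracting shuffle products whose leading terms are known exactly. We replace partitions by nilpotent orbits, and we obtain the analogue of these shuffle products from a variant of the parabolic subgroups of \cite{L}. The interpretation of the sums \eqref{eqn:eis} by equivariant localization is that of \cite{KO, SV}. The only input from number theory is the functional equation, together with the fact that the zeros lie in the open critical strip.

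\section{Eisenstein series and divisibility conditions}
\label{sec:eis}

\subsection{}

Let $\Gamma$ be the quotient of the idele class group of $F$ by the image of the maximal compact subgroup of the ideles, and let $\nu : \Gamma \rightarrow \BR_{>0}$ be the norm. The characters $\Gamma \rightarrow \BC^*$ form a one-dimensional complex Lie group, with identity component $\{\nu^s\}_{s \in \BC}$. We fix an open subgroup $\CC$ of this group. The main examples are the whole group and its identity component. For $\psi \in \CC$, define $\re \psi \in \BR$ by $|\psi| = \nu^{\re \psi}$.

Let $L(\psi)$ be the completed Hecke $L$-function. By a theorem of Hecke, the class of the different in $\Gamma$ is a square $\theta^2$ (\cite[Chapter XIII, \S 12]{W}). The functional equation then says that $\psi(\theta)^{-1}L(\psi)$ is invariant under $\psi \mapsto \nu/\psi$. This function has simple poles at $1$ and $\nu$, and no other poles.

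Let $\kappa(\nu^s) = s$ if $F$ is a number field, and $\kappa(\nu^s) = 1-q^{-s}$ if $F$ is a function field with $q$ constants. Set $\kappa = 1$ on the other components of $\CC$, and define
\begin{equation}
\label{eqn:zeta}
\xi(\psi) = \psi(\theta)^{-1} L(\psi) \kappa(\psi) \kappa(\nu/\psi), \qquad \zeta(\psi) = \xi(\psi) \frac {\kappa(\nu\psi)}{\kappa(\psi)}
\end{equation}
Once we have identified the constant terms, we will only use the following classical properties:
\begin{equation}
\label{eqn:properties}
\xi \in \CO(\CC), \qquad \xi(\psi) = \xi(\nu/\psi), \qquad \xi(\rho) = 0 \ \Rightarrow \ 0 < \re \rho < 1
\end{equation}
The letter $\rho$ will always denote a zero of $\xi$, and $m(\rho)$ its order. We have $m(\rho) = m(\nu/\rho)$, and this number is even if $\rho = \nu/\rho$. So we may fix integers $n(\rho) \geq 0$ such that
\begin{equation}
\label{eqn:half}
m(\rho) = n(\rho) + n(\nu/\rho)
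\end{equation}

\begin{definition}
\label{def:resonant}
A zero $\rho \in \CC$ of $\xi$ is \textbf{resonant} if $\rho^d \in \nu^{\BZ}$ for some $d \geq 1$.
\end{definition}

\noindent For $F = \BQ$ the group $\CC$ is connected, and there are no resonant zeros because the Riemann zeta function does not vanish on the interval $(0,1)$. For a function field, a resonant zero in the identity component corresponds to a Weil number of the form $\sqrt{q}$ times a root of unity. Ordinary curves have no such Weil numbers.

\subsection{}

Let $\CX = \Hom(X^*(T),\CC)$, which is a group of unramified automorphic characters of the split maximal torus $\mathbf{T} \subset \mathbf{G}$. Every weight $\beta$ of $T$ gives a map $\beta : \CX \rightarrow \CC$. For $t \in \ft = \text{Lie }T$, define $\nu^t \in \CX$ by $\beta(\nu^t) = \nu^{\beta(t)}$.

Let $\mathbf{B} = \mathbf{T}\mathbf{N}$ be a Borel subgroup, and $\mathbf{K} \subset \mathbf{G}(\mathbb{A})$ the standard maximal compact subgroup. Consider a smooth compactly supported function $\phi$ on $\mathbf{N}(\mathbb{A})\mathbf{T}(F) \backslash \mathbf{G}(\mathbb{A})/\mathbf{K}$, whose normalized Mellin transform $f$ is supported on $\CX$. Its pseudo-Eisenstein series is
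$$
g \mapsto \sum_{\gamma \in \mathbf{B}(F) \backslash \mathbf{G}(F)} \phi(\gamma g)
$$
The $L^2$-norm of this series is the pairing of $\phi$ with its constant term along $\mathbf{B}$, so the series is determined by that constant term. By the formulas of Langlands and Gindikin--Karpelevich (see \cite[II.1--II.2]{MW}), the Mellin transform of the constant term, taken far in the antidominant cone, is
$$
\sum_{w \in W} w(f) \prod_{\alpha > 0, \ w^{-1}\alpha < 0} c(-\alpha), \qquad \text{where} \quad c(\psi) = \nu(\theta)\frac {L(\psi)}{L(\nu\psi)} = \frac {\zeta(\psi)}{\zeta(\psi^{-1})}
$$
Multiplying by $\prod_{\alpha > 0} \zeta(\alpha)$ yields \eqref{eqn:eis}.

Over a function field, every $f \in \CO(\CX)$ arises in this way. Thus $\CE$ is isomorphic to the space of pseudo-Eisenstein series. Over a number field, the functions $f$ which arise are dense in $\CO(\CX)$ for locally uniform convergence. The ideal $\CS$ below is closed, so Theorem \ref{thm:main} identifies it with the closure of the space of normalized constant terms.

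\subsection{}

Let $e \in \fg$ be a nilpotent element. Let $\text{supp}(e)$ be the set of weights of $T$ in which $e$ has a non-zero component, and consider
$$
\CX_e = \Big\{ \chi \in \CX \ \Big| \ \alpha(\chi) = \nu \text{ for all } \alpha \in \text{supp}(e) \Big\}
$$
This set is either empty or a coset of a closed subgroup of $\CX$. Near any of its points $\chi$, it is parametrized by $\chi \nu^t$ with $t$ in
$$
\ft_e = \Big\{t \in \ft \ \Big| \ [t,e] = 0 \Big\}
$$
Suppose that $\CX_e$ is non-empty. Grade $\fg$ by the restrictions of the weights of $T$ to maps $\CX_e \rightarrow \CC$. Then $e$ is homogeneous of degree $\nu$, so $[e,\fg]$ is a graded subspace. Fix an invariant non-degenerate form on $\fg$. The symplectic form
$$
\big([e,x],[e,y]\big) \mapsto \langle e, [x,y] \rangle
$$
on $[e,\fg]$ pairs degree $\beta$ with degree $\nu/\beta$. Hence the degrees of a homogeneous basis of $[e,\fg]$ can be listed as $\beta_1, \nu/\beta_1, \dots, \beta_d, \nu/\beta_d$, where $2d = \dim (G\cdot e)$. Set
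\begin{equation}
\label{eqn:pi}
\Pi_e = \prod_{i=1}^d \xi(\beta_i) \in \CO(\CX_e)
\end{equation}
By \eqref{eqn:properties}, this does not depend on which member of each pair is called $\beta_i$.

\begin{definition}
\label{def:s}
Let $\CS$ be the set of functions $R \in \CO(\CX)^W$ such that
$$
R|_{\CX_e} \in \Pi_e \cdot \CO(\CX_e)
$$
for all nilpotent $e \in \fg$. We call the conditions in which $e$ is a root vector the \textbf{wheel conditions}.
\end{definition}

\begin{remark}
Let $G = GL_3$, with simple roots $\alpha$ and $\beta$, and let $e$ be a root vector for $\alpha$. Then $\Pi_e = \xi(1) \xi(\alpha+\beta)$, so $R$ must vanish where $\alpha = \nu$ and $\alpha+\beta = \rho$. This is the usual wheel condition. If $G = GL_n$, $F$ has genus one and $e$ is in Jordan form, then $\Pi_e$ is the product that appears in \cite[Section 3]{N3}, up to a unit and a specialization of the parameters.
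\end{remark}

\subsection{}
\label{sub:local}

We will compare $\CE$ and $\CS$ near each point $\chi \in \CX$. Such a point gives a grading
$$
\fg = \bigoplus_{\psi \in \CC} \fg_\psi
$$
in which the weight $\beta$ has degree $\beta(\chi)$. We use the same subscripts for any $T$-stable subspace of $\fg$. Let $H \supseteq T$ be the connected reductive subgroup with Lie algebra $\fh = \fg_1$, and let $W_H$ be its Weyl group. Set
$$
E = \fg_\nu
$$
The elements of $E$ are nilpotent, and $\chi \in \CX_e$ if and only if $e \in E$.

For a representation $V$ of a torus, let $\eu(V)$ be the product of its weights, viewed as a polynomial on the Lie algebra. For a Borel subalgebra $\fb \supset \ft$ with nilradical $\fn$, and for $e \in E$, define
$$
Z_\fb = \eu(\fn_{1/\nu}) \prod_\rho \eu(\fn_\rho)^{m(\rho)} \in \BC[\ft], \qquad \pi_e = \prod_\rho \eu \big([e,\fg_{\rho/\nu}] \big)^{n(\rho)} \in \BC[\ft_e]
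$$
Let $\CI \subset \BC[\ft]^{W_H}$ be the span of the polynomials
\begin{equation}
\label{eqn:generators}
\sum_{w \in W_H} w \left[ \frac {f Z_\fb}{\eu(\fn_1)} \right]
\end{equation}
as $\fb \supset \ft$ and $f \in \BC[\ft]$ vary. These are indeed polynomials, because $\eu(\fn_1)$ is the product of a set of positive roots of $H$. Finally, let
$$
\CJ = \Big\{ R \in \BC[\ft]^{W_H} \ \Big| \ R|_{\ft_e} \in \pi_e \cdot \BC[\ft_e] \text{ for all } e \in E \Big\}
$$
Both $\CI$ and $\CJ$ are homogeneous ideals.

\begin{proposition}
\label{prop:local}
If $\CI \subseteq \CJ$ for all $\chi$, then $\CE \subseteq \CS$. If $\CJ \subseteq \CI$ for all $\chi$, then $\CS \subseteq \CE$.
\end{proposition}

\begin{proof}
We use the local coordinate $t \mapsto \chi \nu^t$. The stabilizer $W_\chi \subseteq W$ acts linearly in this coordinate. It contains $W_H$ as a normal subgroup, and it preserves $\CI$ and $\CJ$. By \eqref{eqn:zeta}, the product of $\zeta(\alpha)$ over the roots of $\fn$ equals $Z_\fb/\eu(\fn_1)$ times a local unit. Grouping the terms of \eqref{eqn:eis} by cosets of $W_\chi$, we find that near $\chi$
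$$
\Eis(f) = \sum_{u \in W_\chi \backslash W} \ \sum_{w \in W_\chi} w \left[ \frac {f_u Z_{u\fb}}{\eu((u\fn)_1)} \right]
$$
where $\fb$ is the standard Borel subalgebra, and $f_u$ is the germ of $u(f)$ times a unit. This shows that $\Eis(f)$ has no poles. Thus $\Eis$ defines a morphism of coherent sheaves on $\CX/W$.

The germs $f_u$ come from the germs of $f$ at distinct points, so they can be chosen independently. Therefore, the completed stalk of the image of $\Eis$ consists of the $W_\chi$-invariant power series whose homogeneous components lie in $\CI$. As $\CX/W$ is affine or Stein, a function $R \in \CO(\CX)^W$ lies in $\CE$ if and only if its Taylor series at every $\chi$ has this form.

Now let $e \in E$. The weights $\beta_i$ and $\nu/\beta_i$ of \eqref{eqn:pi} give opposite linear forms on $\ft_e$. If $\beta_i(\chi) = \rho$, they contribute the exponents $n(\rho)$ and $n(\nu/\rho)$ to $\pi_e$. By \eqref{eqn:half}, we conclude that $\Pi_e$ equals $\pi_e$ times a unit near $\chi$. Divisibility can be tested in completed local rings. So $R \in \CS$ if and only if the homogeneous components of its Taylor series at every $\chi$ lie in $\CJ$.
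\end{proof}

\section{The local ideals}
\label{sec:local}

\subsection{}

In this section we fix $\chi$, and keep the notation of Subsection \ref{sub:local}. We use equivariant Borel--Moore homology with complex coefficients. For any $H$-module $V$, we identify $H_*^H(V)$ with $\BC[\ft]^{W_H}$. The pushforward from a submodule $V'$ is then multiplication by $\eu(V/V')$. If $B_H \subset H$ is the Borel subgroup with Lie algebra $\fb_1$, the localization formula says that \eqref{eqn:generators} equals
$$
\pm \int_{H/B_H} f Z_\fb
$$
Signs will play no role. We start with the inclusion $\CI \subseteq \CJ$, which rests on the following simple instance of dimensional reduction.

\begin{lemma}
\label{lem:quadric}
Let $D$ be a torus, $A : U \rightarrow V$ a map of $D$-modules, and
$$
Y = \Big\{ (x,y) \in U \oplus V^* \ \Big| \ \langle Ax,y \rangle = 0 \Big\}
$$
Then the image of $H_*^D(Y) \rightarrow H_*^D(U \oplus V^*)$ consists of multiples of $\eu(\im A)$. The same holds in $K$-theory, for any diagonalizable group $D$.
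\end{lemma}

\begin{proof}
Let $U^\circ = U \setminus \Ker A$, and view $\Omega = U^\circ \times V^*$ as a vector bundle over $U^\circ$. Then $Y \cap \Omega$ is a subbundle of $\Omega$, and the quotient is the equivariantly trivial line bundle. Every class on $Y \cap \Omega$ is pulled back from $U^\circ$. Its pushforward to $\Omega$ is therefore a multiple of the Euler class of the trivial line bundle, which is zero. So any class pushed forward from $Y$ vanishes on $\Omega$, and thus comes from the complement $\Ker A \oplus V^*$. This subspace has Euler class $\eu(U/\Ker A) = \eu(\im A)$.
\end{proof}

\begin{proposition}
\label{prop:necessary}
We have $\CI \subseteq \CJ$.
\end{proposition}

\begin{proof}
Consider the $H$-module
$$
M = \bigoplus_\rho \big( \fg_{\rho/\nu} \oplus \fg_{1/\rho} \big)^{\oplus n(\rho)}
$$
Let $\mu : M \rightarrow \fg_{1/\nu}$ be the sum, over all summands, of the brackets of the two components. Define $M_\fb \subset M$ by the same formula with $\fn$ in place of $\fg$. Then $\mu$ gives a section of the vector bundle with fiber $\fn_{1/\nu}$ over $H \times_{B_H} M_\fb$. Multiply the localized Euler class of this section by $f$, and push it forward along the proper map to $M$. The result is a class on $\mu^{-1}(0)$, whose image in $H_*^H(M)$ is
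\begin{equation}
\label{eqn:push}
\int_{H/B_H} f \cdot \eu(\fn_{1/\nu}) \cdot \eu(M/M_\fb)
\end{equation}
For $\psi \neq 1$, the space $\fg_\psi/\fn_\psi$ is dual to $\fn_{1/\psi}$. Hence
$$
\eu(M/M_\fb) = \pm \prod_\rho \big[ \eu(\fn_{\nu/\rho}) \eu(\fn_\rho) \big]^{n(\rho)} = \pm \prod_\rho \eu(\fn_\rho)^{m(\rho)}
$$
and so \eqref{eqn:push} equals \eqref{eqn:generators} up to sign.

Given $e \in E$, restrict the equivariance to the torus with Lie algebra $\ft_e$. Apply Lemma \ref{lem:quadric} to the map
$$
A = \ad e : \bigoplus_\rho \fg_{\rho/\nu}^{\oplus n(\rho)} \longrightarrow \bigoplus_\rho \fg_\rho^{\oplus n(\rho)}
$$
The quadric $Y \subset M$ is then given by $\langle e,\mu \rangle = 0$, so it contains $\mu^{-1}(0)$. We conclude that the restriction of \eqref{eqn:push} to $\ft_e$ is divisible by $\eu(\im A) = \pi_e$.
\end{proof}

\subsection{}
\label{sub:orbits}

For the opposite inclusion, we need some facts about the action of $H$ on $E$. For any $e \in E$, we have $[\fg,e] \cap E = [\fh,e]$. So each $H$-orbit is open in the intersection of $E$ with a nilpotent $G$-orbit, and there are finitely many $H$-orbits.

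Let $O$ be one of them, take $e \in O$, and let $S$ be a maximal torus of the stabilizer $H_e$. The graded Jacobson--Morozov theorem (see \cite{L}), applied in the centralizer of $S$, gives an $\fsl_2$-triple $(e,h,e^-)$ which commutes with $S$, with $h \in \fh$ and $e^- \in \fg_{1/\nu}$. After conjugating by $H$, we may assume that $S \subseteq T$ and $h \in \ft$. Then $\text{Lie }S = \ft_e$ by maximality, and
$$
H^*_H(O) = H^*_{H_e}(\text{pt}) = \BC[\ft_e]^{W_e}, \qquad \text{where } W_e = N_{H_e}(S)/Z_{H_e}(S)
$$
From now on, we always choose the representative $e \in O$ in this way.

Let $r \in \ft$ be the element defined by $\beta(r) = \re \beta(\chi)$ for all weights $\beta$. It acts on $\fg_\psi$ by the scalar $\re \psi$. The element
$$
\lambda = r - \frac h2
$$
lies in $\ft_e$, and has real eigenvalues. We have the basic relation
\begin{equation}
\label{eqn:basic}
\ad h = 2(\re \psi - \ad \lambda) \qquad \text{on } \fg_\psi
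\end{equation}
The normal space to $O$ at $e$ is
$$
N_e = E/[\fh,e] \cong E \cap \Ker (\ad e^-)
$$
The eigenvalues of $h$ on $\Ker(\ad e^-)$ are non-positive, so those of $\lambda$ on $N_e$ are at least $1$. In particular,
\begin{equation}
\label{eqn:nonzero}
\eu(N_e) \neq 0 \quad \text{in } \BC[\ft_e]
\end{equation}
Let $L$ be the centralizer of $\ft_e$ in $G$, and $\fl$ its Lie algebra. As $e \in \fl$, the center of $\fl$ is exactly $\ft_e$. The next lemma is the only place where we use the assumption of Theorem \ref{thm:main}.

\begin{lemma}
\label{lem:coprime}
Under the assumption of Theorem \ref{thm:main}, no weight of $\ft_e$ on $\fg_\rho$ is zero or proportional to a weight of $\ft_e$ on $N_e$. In particular, $\fl_\rho = 0$ for all $\rho$, and $\pi_e$ is non-zero and coprime to $\eu(N_e)$.
\end{lemma}

\begin{proof}
Suppose that a root $\beta$ with $\beta(\chi) = \rho$ violates the statement. The annihilator of $\ft_e$ is spanned by $\text{supp}(e)$. So $\beta$ is a rational linear combination of roots of $E$, and $\rho$ is resonant.

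It remains to treat classical groups, and we may assume that $\fg$ is simple. Because $0 < \re \rho < 1$, it suffices to show that $r$ has integer eigenvalues on
\begin{itemize}
\item[(a)] the Lie algebra $\fl$;
\item[(b)] every weight space of $\ft_e$ whose weight is proportional to a weight on $N_e$.
\end{itemize}
Let $\fm \subseteq \fl$ be the reductive subalgebra spanned by $\ft$ and the root spaces of $\fl$ with $\alpha(\chi) = \nu^{\alpha(h)/2}$. It contains the $\fsl_2$-triple. The centralizer of the triple in $\fm$ is a reductive subalgebra of $\text{Lie }H_e$ in which $\ft_e$ is central, so it equals $\ft_e$. Thus $\fm$ has the same center as $\fl$, and $e$ is distinguished in $\fm$. We now use the description of distinguished nilpotents by partitions (\cite[Chapter 8]{CM}). Let $V$ be the standard representation of $\fg$.

In type $A$, we must have $\fm = \fl$. So $V = \bigoplus_a J_a$, where the $J_a$ are the weight spaces of $\ft_e$, and each is a single Jordan block for $e$. The eigenvalues of $r$ on $J_a$ are congruent modulo $\BZ$, which implies (a). The non-zero weights of $\ft_e$ on a given line correspond to a pair of spaces $J_a \otimes J_b^*$ and $J_b \otimes J_a^*$. If $r$ has the eigenvalue $1$ on one of them, then it has integer eigenvalues on both. This implies (b).

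In the other types, we have $\fg = S^2V$ (type $C$) or $\fg = \wedge^2 V$ (types $B$ and $D$). Let $\varepsilon = \frac 12$ in the first case, and $\varepsilon = 0$ in the second. We have
$$
V = V_0 \oplus \bigoplus_a (J_a \oplus J_a^*)
$$
where $\ft_e$ acts on $V_0$ by zero, and on the $J_a$ by independent coordinates $t_a$. As before, each $J_a$ is a single Jordan block. The part of $\fm$ which acts on $V_0$ is semisimple of full rank, so it is a product of symplectic (respectively orthogonal) Lie algebras. Hence all Jordan blocks of $e$ on $V_0$ have even (respectively odd) size. The eigenvalues of $r$ on $V_0$ are those of $h/2$, so they lie in $\varepsilon + \BZ$. This implies (a).

The weights $\pm t_a \pm t_b$ with $a \neq b$ are treated as in type $A$. The remaining non-zero weights are $\pm t_a$ and $\pm 2t_a$. Their weight spaces are $J_a \otimes V_0$, the symmetric (respectively exterior) square of $J_a$, and the duals of these. Let $x$ be the lowest eigenvalue of $r$ on $J_a$. If $x \in \varepsilon+\BZ$, then $r$ has integer eigenvalues on all of these spaces. Up to replacing $J_a$ by its dual, it remains to prove that $x \in \varepsilon + \BZ$ whenever $t_a$ or $2t_a$ is a weight on $N_e$.

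For $t_a$ this is clear, since $r$ then has the eigenvalue $1$ on $J_a \otimes V_0$. For $2t_a$, the square of $J_a$ contains a lowest weight vector for $\fsl_2$ on which $r$ acts by $1$. The eigenvalues of $r$ on lowest weight vectors lie in $2x+2\BZ$ for $S^2J_a$, and in $2x+1+2\BZ$ for $\wedge^2 J_a$. In both cases, we get $x \in \varepsilon+\BZ$.
\end{proof}

\begin{proposition}
\label{prop:sufficient}
Under the assumption of Theorem \ref{thm:main}, we have $\CJ \subseteq \CI$.
\end{proposition}

\begin{proof}
Number the orbits $O_1, \dots, O_\ell$ of $H$ on $E$ so that $Y_k = O_1 \cup \dots \cup O_k$ is closed for all $k$. Let $\CF_k$ be the image of $H_*^H(Y_k)$ in $H_*^H(E)$. This gives a filtration
$$
0 = \CF_0 \subseteq \CF_1 \subseteq \dots \subseteq \CF_\ell = \BC[\ft]^{W_H}
$$
Fix $k$, and let $e$ be the chosen representative of $O = O_k$. Suppose that $R \in \CF_k$ is the image of a class $y \in H_*^H(Y_k)$. The orbit $O$ is a closed submanifold of the open set $E \setminus Y_{k-1}$, so the self-intersection formula gives
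\begin{equation}
\label{eqn:leading}
R|_{\ft_e} = \eu(N_e) \cdot y|_O, \qquad \text{where } y|_O \in \BC[\ft_e]^{W_e}
\end{equation}
If $R|_{\ft_e} = 0$, then $y|_O = 0$ by \eqref{eqn:nonzero}. In that case $y$ comes from $Y_{k-1}$. We have shown that
\begin{equation}
\label{eqn:descent}
R \in \CF_k \ \text{ and } \ R|_{\ft_e} = 0 \qquad \Rightarrow \qquad R \in \CF_{k-1}
\end{equation}

\begin{claim}
\label{claim}
For every $p \in \BC[\ft_e]^{W_e}$, there exists $R' \in \CI \cap \CF_k$ such that
$$
R'|_{\ft_e} = \eu(N_e) \cdot \pi_e \cdot p
$$
\end{claim}

\noindent Assume the Claim, and take $R \in \CJ \cap \CF_k$. Then $\pi_e$ divides \eqref{eqn:leading}, so it divides $y|_O$ by Lemma \ref{lem:coprime}. The polynomial $\pi_e$ is the Euler class of a representation of $H_e$, so $p = y|_O/\pi_e$ is $W_e$-invariant. Let $R'$ be the element which the Claim associates to $p$. By Proposition \ref{prop:necessary} and \eqref{eqn:descent}, we have
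$$
R - R' \in \CJ \cap \CF_{k-1}
$$
Descending induction on $k$ now shows that $\CJ \subseteq \CI$.

\medskip

\noindent We turn to the proof of Claim \ref{claim}. Choose a generic rational element $\eta \in \ft_e$ which is very close to $-\lambda$. It defines a decomposition
$$
\fg = \fu^- \oplus \fl \oplus \fu
$$
according to the sign of its eigenvalues. Let $P$ be the parabolic subgroup with Lie algebra $\fp = \fl \oplus \fu$. We have $\lambda \leq 0$ on $\fp$ and $\lambda \geq 0$ on $\fu^-$. Conversely, $\fu$ contains all the eigenspaces on which $\lambda < 0$. Let $Q = P \cap H$, which is a parabolic subgroup of $H$ with Levi factor $L \cap H$. Consider the proper map
$$
\varphi : \widetilde{Y} = H \times_Q \fp_\nu \longrightarrow E
$$
We will use two facts about representations of $\fsl_2$. The image of $\ad e$ contains all the eigenspaces of $h$ with positive eigenvalue, and $\ad e$ is injective on the sum of those with negative eigenvalue. Note also that $\ad e$ preserves each of $\fu^-$, $\fl$ and $\fu$.

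\medskip

\noindent \emph{Step 1: the geometry of $\varphi$.} By \eqref{eqn:basic}, we have $h \geq 2$ on $\fp_\nu$. Hence $[\fp_1,e] = \fp_\nu$, and the orbit $Q \cdot e$ is open and dense in $\fp_\nu$. It follows that the image of $\varphi$ is $\overline{O} \subseteq Y_k$, and that $\widetilde{Y}$ has a dense open orbit $H/Q_e$, where $Q_e = Q \cap H_e$.

The Lie algebra of $H_e$ is the sum of a reductive part, on which $h = 0$, and a nilpotent ideal, on which $h > 0$. The ideal has $\lambda < 0$ by \eqref{eqn:basic}, so it lies in $\fp$. The element $\eta$ is regular in the Cartan subalgebra $\ft_e$ of the reductive part. Thus $\text{Lie }Q_e$ is a Borel subalgebra of $\text{Lie }H_e$, and $H_e/Q_e$ is a finite disjoint union of flag varieties. As $\varphi^{-1}(O) = H \times_{H_e} \varphi^{-1}(e)$, the subset $H_e/Q_e$ is dense in $\varphi^{-1}(e)$. It is also complete, so it is the whole fiber. Therefore, the restriction of $\varphi$ over $O$ is the projection
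\begin{equation}
\label{eqn:fibration}
H/Q_e \longrightarrow H/H_e
\end{equation}

\noindent \emph{Step 2: the element $R'$.} For any $f \in H_Q^*(\text{pt}) = \BC[\ft]^{W_{L \cap H}}$, set
$$
\gamma = \prod_\rho \eu(\fu_\rho)^{m(\rho)}, \qquad R' = \varphi_* \big( f \gamma \cap [\widetilde{Y}] \big) = \int_{H/Q} f \gamma \cdot \eu(E/\fp_\nu)
$$
By Step 1, we have $R' \in \CF_k$. Choose a Borel subalgebra $\ft \subset \fb \subseteq \fp$ such that $h \geq 0$ on $\fb \cap \fl$. We have $h = -2$ on $\fl_{1/\nu}$, so $\fn_{1/\nu} = \fu_{1/\nu}$, and this space is dual to $E/\fp_\nu$. Lemma \ref{lem:coprime} gives $\fn_\rho = \fu_\rho$ for all $\rho$. Hence
$$
Z_\fb = \pm \gamma \cdot \eu(E/\fp_\nu)
$$
This polynomial is $W_{L \cap H}$-invariant. If we replace $f$ by $f \cdot \eu(\fn_1 \cap \fl)$ in \eqref{eqn:generators}, we therefore obtain $\pm |W_{L \cap H}| \cdot R'$. So $R' \in \CI$.

\medskip

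\noindent \emph{Step 3: the leading term.} We apply \eqref{eqn:basic} together with $0 < \re \rho < 1$. On $\fu_\rho$ we have $h > 0$, so $\ad e : \fu_{\rho/\nu} \rightarrow \fu_\rho$ is surjective. On $\fu^-_{\rho/\nu}$ we have $h < 0$, so $\ad e$ is injective there. Finally, $[e,\fl_{\rho/\nu}] \subseteq \fl_\rho = 0$. We obtain an isomorphism of $\ft_e$-modules
$$
[e,\fg_{\rho/\nu}] \cong \fu_\rho \oplus \fu^-_{\rho/\nu} \cong \fu_\rho \oplus (\fu_{\nu/\rho})^*
$$
By \eqref{eqn:half}, this implies that $\gamma|_{\ft_e} = \pm \pi_e$. Combining \eqref{eqn:leading}, \eqref{eqn:fibration} and the projection formula, we find
$$
R'|_{\ft_e} = \pm \eu(N_e) \cdot \pi_e \cdot \int_{H_e/Q_e} f
$$
Since $\ft_e$ is central in $\fl$, the restriction $f|_{\ft_e}$ can be an arbitrary polynomial. Choose it to be $p \cdot \eu(\text{Lie }H_e/\text{Lie }Q_e)$. The integral is then $p$ times the Euler characteristic of $H_e/Q_e$, which is a positive integer. Rescaling $f$ proves Claim \ref{claim}.
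\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Propositions \ref{prop:local}, \ref{prop:necessary} and \ref{prop:sufficient}.
\end{proof}

\begin{remark}
The proof also describes the structure of the local ideal. It shows that $(\CI \cap \CF_k)/(\CI \cap \CF_{k-1})$ is a free module of rank one over $H^*_{H_e}(\emph{pt})$, for $e \in O_k$.
\end{remark}

\section{Wheel conditions and commuting varieties}
\label{sec:comp}

\subsection{}

For $GL_n$ over function fields, the results quoted in the Introduction only require conditions in codimension two. This does not persist for other groups.

\begin{proposition}
\label{prop:d4}
Let $G$ be adjoint of type $D_4$. Suppose that $\xi$ has a simple zero $\rho$ with $\re \rho = \frac 12$, as it does for $F = \BQ$. Then there exists $R \in \CO(\CX)^W$ which satisfies all the wheel conditions, but does not lie in $\CE$.
\end{proposition}

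\begin{proof}
Let $\alpha_0$ be the central simple root, and $\alpha_1,\alpha_2,\alpha_3$ the other simple roots. Write $a_0,\dots,a_3$ for the corresponding coordinates on $\ft$. As $\rho$ is simple, we have $\rho \neq \nu/\rho$, and we may take $n(\rho) = 1$ and $n(\nu/\rho) = 0$. Define $\chi$ by
$$
\alpha_0(\chi) = \rho/\nu^2, \qquad \alpha_1(\chi) = \alpha_2(\chi) = \alpha_3(\chi) = \nu
$$
For $i \in \{1,2,3\}$, let $e_i$ be a root vector for $\alpha_i$. Inspecting the roots, we see that $W_\chi$ is trivial, that $E$ is spanned by $e_1,e_2,e_3$, and that the only zeros of $\xi$ among the values of the roots are $\rho$ and $\nu/\rho$. Moreover, $\fg_{\rho/\nu}$ has the three roots $\alpha_0+\alpha_i$, and $\fg_\rho$ has the three roots $\alpha_0+\alpha_i+\alpha_j$ with $i<j$.

The wheel condition for $e_1$ thus says that the restriction to $a_1 = 0$ is divisible by $(a_0+a_2)(a_0+a_3)$, and similarly for $e_2$ and $e_3$. All three conditions hold for
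$$
R_0 = a_0^2 + a_0(a_1+a_2+a_3) + a_1a_2+a_1a_3+a_2a_3
$$
On the other hand, let $e = e_1+e_2+e_3$. Then $\ad e : \fg_{\rho/\nu} \rightarrow \fg_\rho$ is an isomorphism, because it goes from the eigenvalue $-1$ of $h$ to the eigenvalue $1$. So $\pi_e = a_0^3$, while $R_0|_{\ft_e} = a_0^2$.

The wheel conditions define a coherent sheaf of ideals on $\CX/W$, and $R_0$ lies in its stalk at $\chi$ (completed, in the algebraic case). This sheaf is generated by global sections. So one of its global sections violates the condition for $e$, and does not lie in $\CS \supseteq \CE$.
\end{proof}

\subsection{}

Let $G$ be any connected complex reductive group. For $g \geq 1$, the genus $g$ \textbf{commuting variety} is
$$
\Comm_g = \left\{ (x_i,y_i)_{1 \leq i \leq g} \in \fg^{2g} \ \Big| \ \sum_{i=1}^g [x_i,y_i] = 0 \right\}
$$
Let $\BT$ be the $(g+1)$-dimensional torus with characters $\sigma_i$, $\bar{\sigma}_i$ and $q$, subject to $\sigma_i \bar{\sigma}_i = q$. It scales $x_i$ by $\sigma_i^{-1}$ and $y_i$ by $\bar{\sigma}_i^{-1}$. Let $\BK$ be the fraction field of its representation ring. Pushing forward to $\fg^{2g}$ gives a map
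$$
\iota : K_{G \times \BT}(\Comm_g) \otimes \BK \longrightarrow \BK[T]^W
$$
which was considered in \cite{SV}.

\begin{corollary}
\label{cor}
The image of $\iota$ consists precisely of the Laurent polynomials
\begin{equation}
\label{eqn:k}
\sum_{w \in W} w \left[ f \prod_{\alpha > 0} \frac {(1-z^\alpha/q) \prod_{i=1}^g (1-\sigma_i z^\alpha)(1-\bar{\sigma}_i z^\alpha)}{1-z^\alpha} \right], \qquad f \in \BK[T]
\end{equation}
\end{corollary}

\begin{proof}
Let $B \subset G$ be the standard Borel subgroup, with nilradical $\fn$. The expression $\sum_i [x_i,y_i]$ is a section of the vector bundle with fiber $\fn$ over $G \times_B \fn^{2g}$. Twist the Koszul complex of this section by $f$, and push it forward to $\fg^{2g}$. The result is supported on $\Comm_g$. It equals \eqref{eqn:k}, up to a non-zero element of $\BK$ and a monomial rescaling of $f$. So the elements \eqref{eqn:k} lie in the image of $\iota$.

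It suffices to prove the converse after extending scalars along an embedding $\BK \hookrightarrow \BC$. Choose one for which $q > 1$ and $|\sigma_i| = \sqrt{q}$ for all $i$, and take
$$
\CC = \BC^*, \qquad \nu = q^{-1}, \qquad \kappa(z) = 1-z, \qquad \xi(z) = z^{-g} \prod_{i=1}^g (1-\sigma_i z)(1-\bar{\sigma}_i z)
$$
These data satisfy \eqref{eqn:properties}. There are no resonant zeros, because $\sigma_1,\dots,\sigma_g,q$ are algebraically independent. Hence the proof of Theorem \ref{thm:main} applies, with $\CX = T$, and it shows that the elements \eqref{eqn:k} span $\CS$.

It remains to check that the image of $\iota$ lies in $\CS$. For a nilpotent $e \in \fg$, let $D \subset T \times \BT$ be the subgroup defined by $\text{Ad}(z)e = q^{-1}e$. The fiber of $D$ over the chosen point of $\BT$ is $\CX_e$. The variety $\Comm_g$ lies in the $D$-invariant quadric
$$
\sum_{i=1}^g \big\langle [e,x_i],y_i \big\rangle = 0
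$$
By Lemma \ref{lem:quadric}, the restriction to $\CX_e$ of any element of the image of $\iota$ is divisible by the product of $1-\sigma_i \beta$, over all $i$ and all the degrees $\beta$ of a homogeneous basis of $[e,\fg]$. These degrees come in pairs $\{\beta,\nu/\beta\}$, and $1-\sigma_i\nu/\beta$ is a unit times $1-\bar{\sigma}_i\beta$. So the product in question is a unit times $\Pi_e$.
\end{proof}

\end{document}
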